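\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\Cs}{$\mathrm{C}^*$-al\-ge\-bra}
\newcommand{\Css}{$\mathrm{C}^*$-sub\-al\-ge\-bra}
\DeclareMathOperator{\id}{id}
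\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title{Regular masas in infinite factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study regular maximal abelian subalgebras (masas) without assuming the existence of a normal conditional expectation. The tensor product of a free group factor, or of a free Araki--Woods factor, with any von Neumann algebra with separable predual is shown to contain no regular masa. Hence there are factors without regular masas of type II$_\infty$ and of every type III$_\lambda$. We also prove that an infinite non-injective factor arising from a free ergodic action of a hyperbolic group has exactly two regular masas up to unitary conjugacy.
\end{abstract}

\section{Introduction}\label{Sec1}

In 1954, J. Dixmier \cite{Dix} called a masa of a factor \emph{regular} if the unitaries which normalize it generate the factor. The question whether every factor has a regular masa was answered in type II$_1$ by D. Voiculescu \cite{Voi}: the free group factors have none. In a II$_1$-factor, a regular masa is the same thing as a Cartan subalgebra, that is, a regular masa which is the range of a faithful normal conditional expectation. In an infinite factor the two notions differ, as $L^\infty[0,1]\subset\BB(L^2[0,1])$ already shows. A masa of $L(\F_2)\vt\BB(\ell^2)$ need not contain a non-zero finite projection, and then Voiculescu's theorem says nothing about it.

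Masas without expectations occur naturally. They appear in the approach of J. Anderson and J. W. Bunce \cite{AB} to the Stone--Weierstrass problem, where a representation is decomposed along a masa of its commutant and one wants the normalizer to be large. In this direction R. Longo \cite{Lon} and S. Popa \cite{Pop} showed that every factor with separable predual contains an irreducible injective subfactor, and Popa found a masa whose normalizer generates a factor. As far as we know, it has remained open whether every infinite factor with separable predual has a regular masa.

Our main theorem gives a negative answer. The classes of groups in the statement are recalled at the end of this section; every non-elementary hyperbolic group is allowed.

\begin{theorem}\label{ThmMain}
Let $M$ be either a free Araki--Woods factor, or the von Neumann algebra of a countable non-amenable group which is weakly amenable and bi-exact. Let $N$ be a non-zero von Neumann algebra with separable predual. Then $M\vt N$ has no regular masa. More generally, if a von Neumann subalgebra $Q\subset M\vt N$ and its relative commutant are both injective, then $Q$ is not regular.
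\end{theorem}

Tensoring with a II$_1$-factor does not change the flow of weights. Taking $M=L(\F_2)$ and a factor $N$ of the appropriate type, we obtain the following.

\begin{corollary}
In type {\rm II}$_\infty$ and in each type {\rm III}$_\lambda$, $0\leq\lambda\leq1$, there is a factor with separable predual which contains neither a regular masa nor a regular irreducible injective subfactor.
\end{corollary}

If an infinite factor $M$ has a Cartan subalgebra $D$, then $D\vt L^\infty[0,1]$ is a second regular masa of $M\cong M\vt\BB(L^2[0,1])$. For crossed products by the above groups there are no others.

\begin{theorem}\label{ThmUnique}
Let a countable weakly amenable bi-exact group $G$ act non-singularly, essentially freely and ergodically on a standard probability space $(X,\mu)$. Let $M$ be a non-injective factor which is stably isomorphic to $L^\infty(X)\rtimes G$. Up to unitary conjugacy, $M$ has exactly one regular masa if it is finite, and exactly two if it is infinite. In the second case, one of them is a Cartan subalgebra and the other is not the range of a normal conditional expectation.
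\end{theorem}

For subalgebras with expectation there is an extensive theory. N. Ozawa and Popa \cite{OP} proved that the normalizer of a diffuse injective subalgebra of a free group factor generates an injective algebra. I. Chifan and T. Sinclair \cite{CS} extended this to hyperbolic groups. Type III factors without Cartan subalgebras were found by D. Shlyakhtenko \cite{Sh2}. All free Araki--Woods factors were treated by C. Houdayer and \'E. Ricard \cite{HR}, see also \cite{BHV}, and tensor products with arbitrary factors were studied by Y. Isono \cite{Iso}. The uniqueness of the Cartan subalgebra in Theorem \ref{ThmUnique} is due to Popa and S. Vaes \cite{PV1}, \cite{PV2} for probability measure preserving actions, and to Houdayer and Vaes \cite{HV} for non-singular ones. What is new here is the treatment of subalgebras without expectation. The argument also applies to the von Neumann algebra generated by any tempered representation of $G$ (Corollary \ref{CorTempered}).

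Several ideas in the proof come from these works. As in \cite{OP}, \cite{Oz3} and \cite{PV1}, we use completely bounded approximations to produce normal functionals, and pass to their square roots in a standard form. As in \cite{Oz1}, \cite{CS} and \cite{PV2}, we then use a nuclear \Cs{} which commutes with the right action modulo compact operators. In those arguments the normalizer is controlled through a trace. We have no trace, and use instead that the commutant of the ambient algebra, together with the masa, generates a von Neumann algebra of type I. Its unitary group moves vectors transitively, up to the center. This gives a completely positive extension which depends on no choice of vector, and which therefore commutes with the normalizer. The use of such extensions goes back to S. Sakai \cite{Sak} and to \cite{AB}.

\bigskip

\noindent We close the introduction with our conventions. All \Cs s, subalgebras and representations are unital, except for ideals and corners. The algebraic, minimal and von Neumann tensor products are written $\odot$, $\otimes$ and $\vt$. The compact operators on $H$ are denoted by $\KK(H)$, and $\omega$ is a fixed free ultrafilter on $\N$.

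We write $(\cM,L^2(\cM),J,L^2(\cM)_+)$ for the standard form of a von Neumann algebra $\cM$, and use the following facts from \cite{Haa}. Each $\psi\in\cM_*^+$ is represented by a unique vector $\psi^{1/2}\in L^2(\cM)_+$. This vector is fixed by $J$, and
\begin{equation}\label{EqPS}
\|\psi^{1/2}-\psi'^{1/2}\|^2\leq\|\psi-\psi'\|.
\end{equation}
If $a\in\cM$ is a unitary and $z$ is a positive central element, then $JzJ=z$ and
\begin{equation}\label{EqCone}
\psi(a^*z\,\cdot\,za)^{1/2}=zaJaJ\psi^{1/2}.
\end{equation}
An automorphism $\beta$ of $\cM$ is implemented by the unitary $U_\beta$ with $U_\beta\psi^{1/2}=(\psi\circ\beta^{-1})^{1/2}$.

A countable group $G$ is \emph{weakly amenable} if there are finitely supported functions $\varphi_n$ on $G$ which converge to $1$ pointwise and have uniformly bounded Herz--Schur multiplier norms. It is \emph{bi-exact} if the left translation action on the spectrum of
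\[\cB_G=\{f\in\ell^\infty(G)\ |\ f-f(\,\cdot\,h)\in c_0(G)\text{ for all }h\in G\}\]
is amenable, see \cite[Chapter 15]{BO}. Hyperbolic groups have both properties, by \cite{Oz2} and \cite[Section 5.3]{BO}.

\section{Equivariant expectations onto type I algebras}\label{Sec2}

Completely bounded projections onto von Neumann subalgebras can be replaced by conditional expectations, by work of E. Christensen and A. M. Sinclair \cite{ChS} and G. Pisier \cite{Pis}. We need a version which preserves normality and equivariance. It takes the place of Ozawa's argument in \cite{Oz3} for approximations which are not completely contractive. The group $\cG$ below is arbitrary.

\begin{proposition}\label{PropExp}
Let $\cU$ be a von Neumann algebra, and $R\subset\cU$ a von Neumann subalgebra of type {\rm I} whose center $Z$ is $\sigma$-finite and central in $\cU$. Let $\cG$ be a group of automorphisms of $\cU$ which leave $R$ globally invariant. Suppose that $\Psi:\cU\to R$ is a normal, completely bounded, $Z$-linear, $\cG$-equivariant map with $\Psi|_R=\id$. Then there is a normal $\cG$-equivariant conditional expectation from $\cU$ onto $R$.
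\end{proposition}

Put $L=R'\cap\cU$. For a map $\tau:L\to Z$ and $\beta\in\cG$, write $\tau^\beta=\beta\circ\tau\circ\beta^{-1}$. We first find a positive map which overlaps uniformly with all of its translates.

\begin{lemma}\label{LemOverlap}
There is a normal positive $Z$-linear map $\chi:L\to Z$ such that
\[\chi(p)+\chi^\beta(1-p)\geq 1/2\]
for every projection $p\in L$ and every $\beta\in\cG$.
\end{lemma}

\begin{proof}
Represent $R$ on a Hilbert space $H$ so that $R'=Z$, and set $\Lambda=\|\Psi\|_{\rm cb}$. By \cite[Theorem 8.3]{Pau} there are completely positive maps $\Phi_1,\Phi_2:\cU\to\BB(H)$ of norm at most $\Lambda$ such that
\[\Phi\begin{pmatrix}x_{11}&x_{12}\\ x_{21}&x_{22}\end{pmatrix}
=\begin{pmatrix}\Phi_1(x_{11})&\Psi(x_{12})\\ \Psi(x_{21}^*)^*&\Phi_2(x_{22})\end{pmatrix}\]
is completely positive. If $\{p_k\}$ is a finite partition of unity by projections of $Z$, then $x\mapsto\sum_kp_k\Phi(p_kx)p_k$ has the same properties and the same off-diagonal entries. Passing to a point-ultraweak cluster point along the partitions, we may assume that $\Phi_1$ and $\Phi_2$ are $Z$-linear and take values in $Z'=R$. Since $\Psi$ is normal, we may then replace $\Phi$ by its normal part. Thus $\Phi_1$ and $\Phi_2$ are also normal.

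For an abelian projection $f\in R$ of central support $1$, define $t_f:R\to Z$ by $frf=t_f(r)f$. Let $v\in R$ be a partial isometry such that $vv^*$, and hence $v^*v$, is such a projection. Set
\[\psi_v(y)=t_{vv^*}(\Psi(vy)v^*),\quad y\in L.\]
Then $\psi_v(1)=1$ and $\psi_{\beta(v)}=(\psi_v)^\beta$. For $a,b\in\cU$, apply $\Phi$ to the positive matrix with rows $(aa^*,ab)$ and $(b^*a^*,b^*b)$, conjugate by ${\rm diag}(1,v)$, and apply $t_{vv^*}$ to each entry. The result is a positive matrix over $Z$, so
\[|t_{vv^*}(\Psi(ab)v^*)|^2\leq t_{vv^*}(\Phi_1(aa^*))\;t_{v^*v}(\Phi_2(b^*b)).\]
Because $y\in L$ commutes with $v$, we can take either $(a,b)=(y,v)$ or $(a,b)=(v,y)$. This gives
\begin{equation}\label{EqTwo}
|\psi_v(y)|^2\leq\Lambda\,t_{vv^*}(\Phi_1(yy^*)),\qquad
|\psi_v(y)|^2\leq\Lambda\,t_{v^*v}(\Phi_2(y^*y)).
\end{equation}

Fix an abelian projection $e\in R$ of central support $1$, and let $\chi=\Lambda\,t_e\circ(\Phi_1+\Phi_2)|_L$. Given $\beta\in\cG$, choose $v\in R$ with $vv^*=e$ and $v^*v=\beta(e)$. The first inequality in \eqref{EqTwo} shows that $|\psi_v(p)|^2\leq\chi(p)$. The second one, applied to $\beta^{-1}(v)$ and $\beta^{-1}(1-p)$, shows that $|\psi_v(1-p)|^2\leq\chi^\beta(1-p)$. Therefore
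\[1=|\psi_v(p)+\psi_v(1-p)|^2\leq2\chi(p)+2\chi^\beta(1-p).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropExp}]
Fix a faithful normal state $\nu$ on $Z$, and let $c=\|\chi(1)\|$. Consider the closed convex set
\[\cC=\{\eta\in L^2(L)_+\ |\ \langle z\eta,\eta\rangle\leq c\,\nu(z)\text{ for all }z\in Z_+\}.\]
By the Radon--Nikodym theorem, $\tau\mapsto\widehat\tau=(\nu\circ\tau)^{1/2}$ is a bijection onto $\cC$ from the set of normal positive $Z$-linear maps $\tau:L\to Z$ with $\tau(1)\leq c$. For $\eta,\eta'\in\cC$, define $(\eta|\eta')\in Z_+$ by $\nu(z(\eta|\eta'))=\langle z\eta,\eta'\rangle$, $z\in Z$. Note that $(\widehat\tau|\widehat\tau)=\tau(1)$.

Under this bijection the action $\tau\mapsto\tau^\beta$ becomes $\eta^\beta=h_\beta U_\beta\eta$, where $h_\beta$ is the square root of the derivative of $\nu$ with respect to $\nu\circ\beta^{-1}$. It follows that
\begin{equation}\label{EqInner}
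(\eta^\beta|\eta'^\beta)=\beta((\eta|\eta')).
\end{equation}

For $\psi,\psi'\in L_*^+$, let $p$ be the support of the positive part of $\psi'-\psi$. Then $\|\psi-\psi'\|=\psi(1)+\psi'(1)-2(\psi(p)+\psi'(1-p))$, so \eqref{EqPS} yields
\[\langle\psi^{1/2},\psi'^{1/2}\rangle\geq\psi(p)+\psi'(1-p).\]
We apply this to $\psi=\nu(z\chi(\cdot))$ and $\psi'=\nu(z\chi^\beta(\cdot))$, for each projection $z\in Z$. By Lemma \ref{LemOverlap} we obtain $(\widehat\chi|\widehat\chi^{\,\beta})\geq1/2$. Hence the closed convex set
\[\cC_0=\{\eta\in\cC\ |\ (\eta|\widehat\chi^{\,\beta})\geq1/2\text{ for all }\beta\in\cG\}\]
is non-empty. It is $\cG$-invariant by \eqref{EqInner}.

Let $\eta_0$ be the unique element of least norm in $\cC_0$. If $\eta\in\cC_0$ and $z\in Z$ is a projection, then $z\eta+(1-z)\eta_0\in\cC_0$. This forces $(\eta_0|\eta_0)\leq(\eta|\eta)$ for all $\eta\in\cC_0$. By \eqref{EqInner}, each $\eta_0^\beta$ has the same property, and so $\eta_0^\beta=\eta_0$. The Cauchy--Schwarz inequality gives $(\eta_0|\eta_0)\geq1/(4c)$. Writing $\eta_0=\widehat{\tau_0}$, we see that $\tau=\tau_0(1)^{-1}\tau_0$ is a normal $\cG$-equivariant conditional expectation from $L$ onto $Z$.

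Finally, write $R=\bigoplus_kZ_k\vt\BB(H_k)$. Since $Z$ is central in $\cU$, we have $\cU=\bigoplus_kL_k\vt\BB(H_k)$ with $L=\bigoplus_kL_k$. Thus $yr\mapsto\tau(y)r$, for $y\in L$ and $r\in R$, extends to a normal conditional expectation from $\cU$ onto $R$. It is equivariant because $\tau$ is.
\end{proof}

\section{Extensions commuting with the normalizer}\label{Sec3}

In this section $A$ is a weakly dense \Css{} of a von Neumann algebra $\cM$, which acts on $L^2(\cM)$. We are given a representation $\pi$ of $A$ on a separable Hilbert space $H$, and a \Css{} $Z_0$ of the center of $A$ such that
\[\pi(Z_0)=\pi(A)'.\]
In particular $\pi(A)'$ is abelian. We do not assume that $\pi$ extends to $\cM$.

\begin{definition}\label{DefApprox}
A \emph{normal approximation} of $\pi$ is a sequence of normal linear maps $\Psi_n:\cM\to\pi(A)''$ such that
\[\sup_n\|\Psi_n\|_{\rm cb}<\infty,\qquad\lim_{n\to\infty}\|\Psi_n(a)-\pi(a)\|=0,\qquad\Psi_n(zx)=\pi(z)\Psi_n(x)\]
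for all $a\in A$, $z\in Z_0$ and $x\in\cM$. A \emph{symmetry} of it is a pair $(u,\beta)$, where $u$ is a unitary on $H$ and $\beta$ is an automorphism of $\cM$, such that $\beta(A)=A$ and $\Psi_n\circ\beta=\Ad u\circ\Psi_n$ for all $n$.
\end{definition}

\begin{proposition}\label{PropExt}
Given a normal approximation of $\pi$, there are positive functionals $\Omega_\xi$ on $\BB(L^2(\cM))$, $\xi\in H$, with the following properties.
\begin{enumerate}
\item $\Omega_\xi(a)=\langle\pi(a)\xi,\xi\rangle$ for $a\in A$, and $\Omega_\xi(JT^*J)=\Omega_\xi(T)$ for all $T$.
\item For each $\xi$ there is a completely positive map $E_\xi:\cM'\to\pi(A)'$ such that
\[\Omega_\xi(ay)=\langle\pi(a)E_\xi(y)\xi,\xi\rangle,\quad a\in A,\ y\in\cM'.\]
\item Let $S\subset\BB(L^2(\cM))$ be a \Cs{} containing $A$, and suppose that
\[\Omega_\xi\left([T,JaJ]^*[T,JaJ]\right)=0\quad\text{for all }T\in S,\ a\in A,\ \xi\in H.\]
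Then $\pi$ extends to a unital completely positive map $\theta:S\to\BB(H)$ such that $\theta(T)$ commutes with $u$ whenever $(u,\beta)$ is a symmetry and $T\in S$ commutes with $U_\beta$.
\end{enumerate}
\end{proposition}

The functionals will come from vectors in an ultrapower. We use the following theorem of Y. Raynaud \cite{Ray}, see also \cite[Section 3]{AH}.

\begin{theorem}\label{ThmRay}
Let $\cU$ be the von Neumann algebra generated, on the Hilbert space ultrapower $L^2(\cM)^\omega$, by the bounded sequences in $\cM$. Then $\cU$ is in standard form, with the ultrapowers of $J$ and of $L^2(\cM)_+$ as its conjugation and its positive cone.
\end{theorem}

An operator on $L^2(\cM)$ acts on the ultrapower as a constant sequence, and we denote it by the same symbol. For an automorphism $\beta$ of $\cM$, the unitary $U_\beta$ normalizes $\cU$ and preserves the positive cone. It is therefore the canonical implementation of an automorphism of $\cU$, which we again call $\beta$.

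\begin{lemma}\label{LemTheta}
There is a normal unital completely positive map $\Theta:\cU\to\pi(A)''$ such that $\Theta|_A=\pi$ and $\Theta\circ\beta=\Ad u\circ\Theta$ for every symmetry $(u,\beta)$.
\end{lemma}

\begin{proof}
If $f$ is a normal functional on $\pi(A)''$, then $(f\circ\Psi_n)_n$ is a bounded sequence of vector functionals on $\cM$, and so it defines a normal functional on $\cU$. By duality we obtain a normal map $\Psi:\cU\to\pi(A)''$ which sends a bounded sequence $(x_n)_n$ to the ultraweak limit of $\Psi_n(x_n)$ along $\omega$. It is completely bounded by Kaplansky's density theorem. Moreover $\Psi|_A=\pi$, $\Psi(zx)=\pi(z)\Psi(x)$ for $z\in Z_0$, and $\Psi\circ\beta=\Ad u\circ\Psi$ for every symmetry.

Let $R_0$ be the weak closure of $A$ in $\cU$. The restriction of $\Psi$ to $R_0$ is a normal $*$-homomorphism onto $\pi(A)''$. Let $q$ be its support, a central projection of $R_0$, and set $R=R_0q$. Then $\Psi|_R$ is an isomorphism onto $\pi(A)''$. Hence $R$ is of type I, and its center is $Z_0q$, which is $\sigma$-finite and central in $q\cU q$. The symmetries form a group, and each of them fixes $q$ and leaves $R$ invariant. Applying Proposition \ref{PropExp} to $(\Psi|_R)^{-1}\circ\Psi$ on $q\cU q$, we obtain a normal equivariant conditional expectation $\Theta_0:q\cU q\to R$. The map $\Theta(x)=\Psi(\Theta_0(qxq))$ has the required properties.
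\end{proof}

\begin{proof}[Proof of Proposition \ref{PropExt}]
For $\xi\in H$, let $\zeta(\xi)\in L^2(\cM)^\omega$ be the vector in the positive cone which represents the normal functional $\langle\Theta(\cdot)\xi,\xi\rangle$ on $\cU$. Define
\[\Omega_\xi(T)=\langle T\zeta(\xi),\zeta(\xi)\rangle.\]
The map $\zeta$ is norm continuous by \eqref{EqPS}. Since $A$ lies in the multiplicative domain of $\Theta$, it follows from \eqref{EqCone} and Lemma \ref{LemTheta} that
\begin{equation}\label{EqZeta}
\zeta(\pi(za)\xi)=zaJaJ\,\zeta(\xi),\qquad\zeta(u\xi)=U_\beta\zeta(\xi),
\end{equation}
for positive $z\in Z_0$, unitary $a\in A$, and every symmetry $(u,\beta)$.

Statement (i) holds because $\Theta|_A=\pi$ and $J\zeta(\xi)=\zeta(\xi)$.

For (ii), let $y\in\cM'$ be positive. The functional $a\mapsto\Omega_\xi(ay)$ on $A$ is positive and dominated by $\|y\|\langle\pi(\cdot)\xi,\xi\rangle$. It is therefore given by a unique positive element $E_\xi(y)\in\pi(A)'$ supported on $\overline{\pi(A)\xi}$. The resulting linear map is positive with abelian range, hence completely positive.

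To prove (iii), fix a cyclic vector $\xi$ for $\pi(A)$. It exists because $\pi(A)'$ is abelian and $H$ is separable. We claim that the vectors $\pi(za)\xi$, with $z\in Z_0$ positive and $a\in A$ unitary, are dense in $H$. Let $\eta=\pi(b)\xi$ with $b\in A$. On $\pi(A)'$ the vector functional of $\eta$ is dominated by $\|b\|^2$ times that of $\xi$, so it equals the vector functional of $\pi(z)\xi$ for some positive $z\in Z_0$. Thus $y\pi(z)\xi\mapsto y\eta$, $y\in\pi(A)'$, defines a partial isometry in $\pi(A)''$. Its initial and final spaces are cyclic for the abelian algebra $\pi(A)'$, so the corresponding projections of $\pi(A)''$ are abelian, and in particular finite. Hence it extends to a unitary of $\pi(A)''$. By Kaplansky's density theorem this unitary is a strong limit of operators $\pi(a)$ with $a\in A$ unitary, and the claim follows.

Let $(\sigma,\xi')$ be the GNS-representation of $\Omega_\xi|_S$. By (i), the formula $V\pi(a)\xi=\sigma(a)\xi'$ defines an isometry $V$ on $H$, and $\theta=V^*\sigma(\cdot)V$ is a unital completely positive extension of $\pi$. The hypothesis on $S$ says that $[T,JaJ]\zeta(\xi)=0$ for $T\in S$ and $a\in A$. For $\eta=\pi(za)\xi$ as in the claim and $T\in S$, we have $a^*zTza\in S$, and so \eqref{EqZeta} gives
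\[\Omega_\eta(T)=\langle(a^*zTza)JaJ\zeta(\xi),JaJ\zeta(\xi)\rangle=\Omega_\xi(a^*zTza)=\langle\theta(T)\eta,\eta\rangle.\]
By continuity, $\Omega_\eta(T)=\langle\theta(T)\eta,\eta\rangle$ for all $\eta\in H$. If $(u,\beta)$ is a symmetry and $T$ commutes with $U_\beta$, then $\Omega_{u\eta}(T)=\Omega_\eta(T)$ for all $\eta$, again by \eqref{EqZeta}. This means that $u^*\theta(T)u=\theta(T)$.
\end{proof}

\section{Absence of regular masas}\label{Sec4}

We now apply Proposition \ref{PropExt} to tensor products. The following definition collects the properties of $M$ which are needed. Condition (ii) is essentially the strong condition (AO) of \cite{HI}.

\begin{definition}\label{DefAdm}
Let $M$ be a non-zero von Neumann algebra with separable predual and with no injective direct summand, and let $B\subset M$ be a weakly dense \Css. We call $(M,B)$ \emph{admissible} if the following hold.
\begin{enumerate}
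\item There are normal finite rank maps $\varphi_n:M\to M$ with range in $B$ such that $\sup_n\|\varphi_n\|_{\rm cb}<\infty$ and $\|\varphi_n(b)-b\|\to0$ for all $b\in B$.
\item There is a nuclear \Cs{} $S\subset\BB(L^2(M))$ which contains $B$ and commutes with $JBJ$ modulo compact operators.
\end{enumerate}
\end{definition}

\begin{proposition}\label{PropTensor}
Let $(M,B)$ be admissible, $C$ a \Cs, and $\pi_0$ a representation of $B\otimes C$ on a separable Hilbert space $H$. Let $Q$ be a von Neumann subalgebra of $\pi_0(B\otimes C)'$ such that $Q$ and $Q^c=Q'\cap\pi_0(B\otimes C)'$ are injective. Let $P$ be the von Neumann algebra generated by the unitaries of $\pi_0(B\otimes C)'$ which normalize $Q$. Then $b\mapsto\pi_0(b\otimes1)$ extends to a unital completely positive map from $S$ into $P'$.
\end{proposition}

Recall that a von Neumann algebra $Q\subset\BB(H)$ is injective if and only if $Q'$ is, and that in this case the product map $Q'\odot Q\to\BB(H)$ is continuous for the minimal tensor norm, \cite{Con}, \cite{EL}, \cite[Theorems 3.8.5 and 9.3.4]{BO}. We say \emph{min-continuous} for short. The next lemma is also well known.

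\begin{lemma}\label{LemMin}
Let $\pi$ be a representation of a \Cs{} $B$ on $H$.
\begin{enumerate}
\item Let $P\subset\pi(B)'$ be a von Neumann algebra. If $\pi$ extends to a unital completely positive map $\theta:S\to P'$ on a nuclear \Cs{} $S\supset B$, then the product map $B\odot P\to\BB(H)$ is min-continuous.
\item If the product map $B\odot\pi(B)'\to\BB(H)$ is min-continuous, then $\pi(B)'$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The map $s\otimes y\mapsto\theta(s)y$ is contractive on $S\otimes_{\max}P=S\otimes P$, which contains $B\otimes P$.

(ii) By Arveson's theorem the product map extends to a unital completely positive map on $B\otimes\BB(H)$. Its multiplicative domain contains $B\otimes1$. Hence its restriction to $1\otimes\BB(H)$ is a conditional expectation onto $\pi(B)'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropTensor}]
Set $C_1=C\otimes Q\otimes Q^c$ and $A=B\otimes C_1$. Since $Q$ and $Q^c$ are injective, multiplication defines a representation $\pi$ of $A$ on $H$ which extends $\pi_0$. Its commutant is the center of $Q^c$. We let $Z_0$ be this center, placed in the last tensor factor of $A$.

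Let $\cN=C_1^{**}$ and $\cM=M\vt\cN$. Then $A$ is weakly dense in $\cM$, and $L^2(\cM)=L^2(M)\otimes L^2(\cN)$, with the tensor product of the two conjugations. Let $\overline\pi:\cN\to\BB(H)$ be the normal extension of $\pi|_{C_1}$. For each $n$, write $\varphi_n=\sum_kf_k(\cdot)b_k$ as a finite sum with $f_k\in M_*$ and $b_k\in B$, and define
\[\Psi_n(x)=\sum_k\pi(b_k\otimes1)\,\overline\pi((f_k\otimes\id)(x)),\quad x\in\cM.\]
This map is normal, and it agrees with $\pi\circ(\varphi_n\otimes\id)$ on $A$. Thus $\|\Psi_n\|_{\rm cb}\leq\|\varphi_n\|_{\rm cb}$ by Kaplansky's density theorem, and $(\Psi_n)_n$ is a normal approximation of $\pi$.

Suppose that a unitary $u\in\pi_0(B\otimes C)'$ normalizes $Q$. It also normalizes $Q^c$, so $\id\otimes\Ad u\otimes\Ad u$ is an automorphism of $C_1$. Its extension $\gamma$ to $\cN$ satisfies $\overline\pi\circ\gamma=\Ad u\circ\overline\pi$. Therefore $(u,\id\otimes\gamma)$ is a symmetry, and $U_{\id\otimes\gamma}=1\otimes U_\gamma$.

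Let $\Omega_\xi$ and $E_\xi$ be given by Proposition \ref{PropExt}. We claim that $\Omega_\xi$ vanishes on $\KK(L^2(M))\otimes1$. If not, the functional $T\mapsto\Omega_\xi(T\otimes1)$ on $\BB(L^2(M))$ has a non-zero normal part. It then dominates $T\mapsto\langle T\eta,\eta\rangle$ for some non-zero $\eta\in L^2(M)$. On $B\odot M'$ it is given by
\[b\otimes y\longmapsto\langle\pi(b\otimes1)E_\xi(y\otimes1)\xi,\xi\rangle.\]
This is min-continuous, since $E_\xi$ is completely positive and $\pi(A)'$ is abelian. The GNS-representation of the dominated functional $b\otimes y\mapsto\langle by\eta,\eta\rangle$ is therefore min-continuous as well. It is the product map on $\overline{BM'\eta}=qL^2(M)$, where $q$ is a non-zero central projection of $M$. By Lemma \ref{LemMin} (ii), $M'q$ is injective, and hence so is $Mq$. This contradiction proves the claim.

By the Cauchy--Schwarz inequality, each $\Omega_\xi$ vanishes on the \Cs{} $\KK(L^2(M))\otimes\BB(L^2(\cN))$. This algebra contains $[T,JaJ]$ for all $T\in S\otimes C_1$ and $a\in A$, as one checks on elementary tensors. Proposition \ref{PropExt} (iii) now gives an extension $\theta$ of $\pi$ to $S\otimes C_1$. Since $S\otimes1$ commutes with all the unitaries $1\otimes U_\gamma$, we have $\theta(S\otimes1)\subset P'$.
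\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
We first check that $M$ belongs to an admissible pair. If $M=L(G)$, take $B=\mathrm{C}^*_r(G)$. As $G$ is non-amenable, $M$ has no injective direct summand. The Fourier multipliers given by weak amenability satisfy condition (i) of Definition \ref{DefAdm}. The \Cs{} generated by $B$ and $\cB_G$ on $\ell^2(G)$ is nuclear by bi-exactness, and it satisfies condition (ii).

A free Araki--Woods factor \cite{Sh1} is a non-injective factor acting standardly on the full Fock space over a separable Hilbert space of dimension at least two. It is generated by the operators $s(\xi)=\ell(\xi)+\ell(\xi)^*$, where $\ell(\xi)$ is the left creation operator and $\xi$ runs over a closed real subspace $K$. Let $B$ be the \Cs{} generated by these operators, and $S$ the Toeplitz--Cuntz algebra generated by all left creation operators. Then $S$ is nuclear. The algebra $JBJ$ lies in the \Cs{} generated by the right creation operators, which commutes with $S$ modulo compact operators. So (ii) holds. In \cite[Section 3]{HR}, Houdayer and Ricard construct a net of normal maps on $M$, with completely bounded norms tending to $1$, which act on Wick products by
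\[W(\xi_1\otimes\cdots\otimes\xi_k)\longmapsto f(k)\,W(T\xi_1\otimes\cdots\otimes T\xi_k),\quad\xi_j\in K.\]
Here $f$ is finitely supported and tends to $1$ pointwise, and $T$ is a finite rank contraction which preserves $K$ and tends to $1$ strongly. These Wick products span a dense subspace of $B$ and depend norm continuously on the $\xi_j$. Since $B$ is separable, (i) follows.

The conclusion of the theorem is unchanged by anti-isomorphisms, and $N$ is arbitrary. So it suffices to prove it for $M'\vt N$ acting on $L^2(M)\otimes L^2(N)$. This algebra is the commutant of $B\otimes N'$. Suppose that it has a regular subalgebra $Q$ which is injective and has injective relative commutant. By Proposition \ref{PropTensor} and Lemma \ref{LemMin} (i), the product map on $B\odot(M'\vt N)$ is min-continuous. Then so is the product map $B\odot M'\to\BB(L^2(M))$, and $M$ is injective by Lemma \ref{LemMin} (ii). This is a contradiction. A masa is injective and equal to its relative commutant, so the first assertion is a special case.
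\end{proof}

Proposition \ref{PropTensor} does not require the representation of $B$ to be normal on $M$. This has the following consequence.

\begin{corollary}\label{CorTempered}
Let $G$ be a countable non-amenable group which is weakly amenable and bi-exact. Let $\pi$ be a unitary representation of $G$ on a separable Hilbert space which is weakly contained in the regular representation. If $\pi(G)''$ has a regular masa, then it is injective.
\end{corollary}

\begin{proof}
Represent $\pi(G)''$ in standard form. Its commutant is then anti-isomorphic to it, and so has a regular masa. Apply Proposition \ref{PropTensor} with $B=\mathrm{C}^*_r(G)$ and $C=\C$, and then Lemma \ref{LemMin}.
\end{proof}

\section{Regular masas in crossed products}\label{Sec5}

This section contains the proof of Theorem \ref{ThmUnique}, and we keep its notation. We may assume that $X$ is a zero-dimensional compact metric space on which $G$ acts by homeomorphisms. Let $\alpha$ be the action on $C(X)$, and let $A_0=C(X)\rtimes_rG$, with canonical unitaries $w_g$. For $x\in X$, define a representation $\rho_x$ of $A_0$ on $\ell^2(G)$ by
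\[\rho_x(f)\delta_g=f(gx)\delta_g,\qquad\rho_x(w_h)\delta_g=\delta_{hg}.\]

By a \emph{space over $X$} we mean a standard $\sigma$-finite measure space $(Y,\nu)$ with a Borel map $\kappa:Y\to X$ under which null sets have null preimages. It determines the representation $\rho_Y=\int_Y^\oplus\rho_{\kappa(y)}\,d\nu(y)$ and the diagonal algebra $L^\infty(Y)$. Up to unitary equivalence, the pair $(\rho_Y,L^\infty(Y))$ is unchanged if $\nu$ is replaced by an equivalent measure. It is also unchanged if $\kappa(y)$ is replaced by $g(y)\kappa(y)$ for a Borel map $g:Y\to G$, since a right translation intertwines $\rho_x$ and $\rho_{gx}$.

The commutant of $\rho_{X\times\N}$ is isomorphic to $(L^\infty(X)\rtimes G)\vt\BB(\ell^2)$, and $L^\infty(X\times\N)$ is a Cartan subalgebra of it. As $M$ is isomorphic to a corner of this factor, we may assume that $M=\pi_0(A_0)'$ for a subrepresentation $(\pi_0,H)$ of $\rho_{X\times\N}$.

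\begin{proposition}\label{PropModel}
For every regular masa $D$ of $M$, there is a space $Y$ over $X$ such that $(\pi_0,D)$ is unitarily equivalent to $(\rho_Y,L^\infty(Y))$.
\end{proposition}

Fix a regular masa $D$, and set $C=C(X)\otimes D$ and $A=C\rtimes_rG=A_0\otimes D$. Multiplication defines a representation $\pi$ of $A$ on $H$ with $\pi(A)'=D$, and we take $Z_0=D$. Let $\cN=C^{**}$, with the extended action $\alpha$, and let $\cM=\cN\rtimes G$. The standard form of $\cM$ is realized on $L^2(\cN)\otimes\ell^2(G)$, where for $c\in\cN$ and $g,h\in G$,
\begin{align*}
c(\eta\otimes\delta_g)&=c\eta\otimes\delta_g,&
w_h(\eta\otimes\delta_g)&=U_{\alpha_h}\eta\otimes\delta_{hg},\\
Jc^*J(\eta\otimes\delta_g)&=\alpha_g(c)\eta\otimes\delta_g,&
Jw_hJ(\eta\otimes\delta_g)&=\eta\otimes\delta_{gh^{-1}}.
\end{align*}
Let $e_g$ be the projection onto $L^2(\cN)\otimes\C\delta_g$. Denote by $E:\cM\to\cN$ the canonical expectation, and by $\overline\pi$ the normal extension of $\pi|_C$ to $\cN$. With the functions $\varphi_n$ given by weak amenability, set
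\[\Psi_n(x)=\sum_{g\in G}\varphi_n(g)\,\overline\pi(E(xw_g^*))\,\pi(w_g),\quad x\in\cM.\]
On $A$ this is the composition of $\pi$ with the multiplier $cw_g\mapsto\varphi_n(g)cw_g$, whose completely bounded norm is at most the Herz--Schur norm of $\varphi_n$. As in Section \ref{Sec4}, it follows that $(\Psi_n)_n$ is a normal approximation of $\pi$. Let $\Omega_\xi$ and $E_\xi$ be given by Proposition \ref{PropExt}.

\begin{lemma}\label{LemMass}
There exist $\xi\in H$ and $g\in G$ such that $\Omega_\xi(e_g)>0$.
\end{lemma}

\begin{proof}
Suppose not. Then each $\Omega_\xi$ vanishes on $I=\BB(L^2(\cN))\otimes\KK(\ell^2(G))$. Let $S$ be the \Cs{} generated by $A$ and $1\otimes\cB_G$. The formulas above show that $S$ and $JAJ$ consist of multipliers of $I$, and that their generators commute modulo $I$. Hence Proposition \ref{PropExt} (iii) gives an extension $\theta:S\to\BB(H)$ of $\pi$.

Let $S_0\subset S$ be generated by $A_0$ and $1\otimes\cB_G$. It is a quotient of the full crossed product of $C(X)\otimes\cB_G$ by an amenable action, so it is nuclear. Let $u\in M$ be a unitary normalizing $D$. The automorphism $\id\otimes\Ad u$ of $C$ extends to an automorphism $\gamma$ of $\cN$ which commutes with $\alpha$, and then to an automorphism $\beta$ of $\cM$ which fixes each $w_g$. The pair $(u,\beta)$ is a symmetry, and $U_\beta=U_\gamma\otimes1$ commutes with $S_0$. Since $D$ is regular, we conclude that $\theta(S_0)\subset M'$. By Lemma \ref{LemMin}, applied to $\pi_0$, the factor $M$ is injective. This contradicts the assumption.
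\end{proof}

\begin{proof}[Proof of Proposition \ref{PropModel}]
Write $D=L^\infty(Y,\nu)$ for a standard probability space, and decompose $\pi_0=\int_Y^\oplus\pi_y\,d\nu(y)$ with diagonal algebra $D$. Since $D$ is a masa of $\pi_0(A_0)'$, almost every $\pi_y$ is irreducible. Each unitary $u\in M$ normalizing $D$ induces a non-singular automorphism $T_u$ of $Y$ such that $\pi_{T_uy}$ is equivalent to $\pi_y$ almost everywhere. For these facts, see \cite[Section IV.8]{Tak}.

Take $\xi=(\xi_y)_y$ and $g$ from Lemma \ref{LemMass}, and let $m_y$ be the measure on $X$ given by $f\mapsto\langle\pi_y(f)\xi_y,\xi_y\rangle$. Let $p\in C(X)$ be a projection, and let $d\in D$ be self-adjoint. Since $d$ is central in $\cM$, Proposition \ref{PropExt} (i) and (ii) give
\[\langle dE_\xi(JpJ)\xi,\xi\rangle=\Omega_\xi(dJpJ)=\Omega_\xi(JdpJ)=\Omega_\xi(dp)=\int_Yd(y)\,m_y(p)\,d\nu(y).\]
Thus $E_\xi(JpJ)(y)=m_y(p)/m_y(X)$ for almost every $y$ with $\xi_y\neq0$.

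Let $p_1,\dots,p_k$ be the projections of a clopen partition of $X$. On the range of $e_g$, the operators $Jp_jJ$ and $\alpha_g(p_j)$ coincide. Hence $e_g\leq\sum_j\alpha_g(p_j)Jp_jJ$, and
\[0<\Omega_\xi(e_g)\leq\int_{\{\xi_y\neq0\}}\sum_j\frac{m_y(\alpha_g(p_j))\,m_y(p_j)}{m_y(X)}\,d\nu(y)\leq\int_Y\max_jm_y(p_j)\,d\nu(y).\]
Along a refining sequence of partitions with mesh tending to zero, the last integrand decreases to the largest mass of an atom of $m_y$. Therefore $m_y$ has an atom for all $y$ in a set of positive measure.

Let $Y_0$ be the set of $y$ for which $\pi_y(C(X))$ has a common eigenvector. Fix a sequence of measurable vector fields which is total in each fiber. Then $y\in Y_0$ if and only if the spectral measure of one of these fields at $y$ has an atom. So $Y_0$ is measurable, and we have just seen that it is non-null. It is invariant under each $T_u$ up to null sets. Since $D$ is regular and $M$ is a factor, $Y_0$ is conull. Selecting such an atom measurably, and projecting the vector field onto its eigenspace, we obtain a Borel map $\kappa:Y\to X$ and a measurable field of unit vectors $\eta=(\eta_y)_y$ with
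\[\pi_y(f)\eta_y=f(\kappa(y))\eta_y,\quad f\in C(X).\]

The measure $\kappa_*\nu$ is the spectral measure of $\eta\in H$ for $\pi_0(C(X))$, so it is absolutely continuous with respect to $\mu$. Thus $Y$ is a space over $X$, and $\kappa(y)$ has trivial stabilizer almost everywhere. The vectors $\pi_y(w_h)\eta_y$, $h\in G$, are then eigenvectors for the distinct points $h\kappa(y)$. By irreducibility they form an orthonormal basis. Sending this basis to $(\delta_h)_{h\in G}$ in each fiber gives the required equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmUnique}]
Let $D$ be a regular masa, and let $(Y,\nu)$, $\kappa$ and $T_u$ be as in the preceding proof. Among the countable unions of Borel sets on which $\kappa$ is injective, choose one of maximal measure and call it $Y_1$. The representations $\rho_x$ and $\rho_{x'}$ are equivalent only if $Gx=Gx'$. Hence $\kappa(T_uy)\in G\kappa(y)$ almost everywhere, and $Y_1$ is invariant under each $T_u$ up to null sets. So $Y_1$ is either conull or null.

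Suppose that $Y_1$ is conull. Then $Y$ is isomorphic over $X$ to a Borel subset of $X\times\N$. Let $D'$ be another regular masa in this case, with corresponding subset $Y'$. Since $\rho_Y$ and $\rho_{Y'}$ are both equivalent to $\pi_0$, the projections $1_Y$ and $1_{Y'}$ are equivalent in $\rho_{X\times\N}(A_0)'$. By ergodicity and Hopf's comparison theory, there is a non-singular bijection from $Y$ onto $Y'$, up to null sets, which is piecewise of the form $(x,i)\mapsto(gx,j)$. Indeed, in the semifinite case the two sets have the same invariant measure, and in type III any two non-null sets are so related. It follows that $(\pi_0,D)$ and $(\pi_0,D')$ are unitarily equivalent. The unitary commutes with $\pi_0(A_0)$, and so belongs to $M$.

Suppose that $Y_1$ is null. Then the conditional measures of $\nu$ on the fibers of $\kappa$ are non-atomic. By Rohlin's theorem on measurable partitions \cite{Roh}, $Y$ is isomorphic over $X$ to $X\times[0,1]$ with the product of $\kappa_*\nu$ and Lebesgue measure. Divide $[0,1]$ into intervals $I_g$ of positive length indexed by $G$, and replace $\kappa$ by the map $\kappa'$ with $\kappa'(x,t)=gx$ for $t\in I_g$. The conditional measures are still non-atomic, and $\kappa'_*\nu$ is equivalent to $\mu$ by ergodicity. A second application of Rohlin's theorem shows that $(\pi_0,D)$ is unitarily equivalent to the pair associated with $(X,\mu)\times[0,1]$. In particular $M$ is infinite, and any two regular masas in this case are conjugate by a unitary of $M$.

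Thus there is at most one conjugacy class if $M$ is finite, and there are at most two if $M$ is infinite. It remains to exhibit them. Every projection of $\rho_{X\times\N}(A_0)'$ is equivalent to a projection of $L^\infty(X\times\N)$, so $M$ has a Cartan subalgebra $D_0$. If $M$ is infinite, then $D_0\vt L^\infty[0,1]$ is a regular masa of $M\vt\BB(L^2[0,1])\cong M$. A normal conditional expectation onto it would give, after slicing by a normal state of $D_0$, a normal conditional expectation from $\BB(L^2[0,1])$ onto $L^\infty[0,1]$. There is no such expectation, so the two masas are not conjugate.
\end{proof}

For a concrete example, the hyperbolic group ${\rm SL}_2(\Z)$ acts essentially freely and ergodically on the two-dimensional torus, and the crossed product is the non-injective II$_1$-factor $L(\Z^2\rtimes{\rm SL}_2(\Z))$.

\begin{corollary}
Every regular masa of $L(\Z^2\rtimes{\rm SL}_2(\Z))\vt\BB(\ell^2)$ is unitarily conjugate to $L(\Z^2)\vt D$, where $D$ is either an atomic or a diffuse masa of $\BB(\ell^2)$.
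\end{corollary}

\begin{thebibliography}{99}
\bibitem{AB} J. Anderson and J. W. Bunce, \emph{Stone--Weierstrass theorems for separable $\mathrm{C}^*$-algebras}, J. Operator Theory 6 (1981), 363--374.
\bibitem{AH} H. Ando and U. Haagerup, \emph{Ultraproducts of von Neumann algebras}, J. Funct. Anal. 266 (2014), 6842--6913.
\bibitem{BHV} R. Boutonnet, C. Houdayer and S. Vaes, \emph{Strong solidity of free Araki--Woods factors}, Amer. J. Math. 140 (2018), 1231--1252.
\bibitem{BO} N. P. Brown and N. Ozawa, \emph{$\mathrm{C}^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.
\bibitem{CS} I. Chifan and T. Sinclair, \emph{On the structural theory of {\rm II}$_1$ factors of negatively curved groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 1--33.
\bibitem{ChS} E. Christensen and A. M. Sinclair, \emph{On von Neumann algebras which are complemented subspaces of $B(H)$}, J. Funct. Anal. 122 (1994), 91--102.
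\bibitem{Con} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976), 73--115.
\bibitem{Dix} J. Dixmier, \emph{Sous-anneaux ab\'eliens maximaux dans les facteurs de type fini}, Ann. of Math. 59 (1954), 279--286.
\bibitem{EL} E. G. Effros and E. C. Lance, \emph{Tensor products of operator algebras}, Adv. Math. 25 (1977), 1--34.
\bibitem{Haa} U. Haagerup, \emph{The standard form of von Neumann algebras}, Math. Scand. 37 (1975), 271--283.
\bibitem{HI} C. Houdayer and Y. Isono, \emph{Unique prime factorization and bicentralizer problem for a class of type {\rm III} factors}, Adv. Math. 305 (2017), 402--455.
\bibitem{HR} C. Houdayer and \'E. Ricard, \emph{Approximation properties and absence of Cartan subalgebra for free Araki--Woods factors}, Adv. Math. 228 (2011), 764--802.
\bibitem{HV} C. Houdayer and S. Vaes, \emph{Type {\rm III} factors with unique Cartan decomposition}, J. Math. Pures Appl. 100 (2013), 564--590.
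\bibitem{Iso} Y. Isono, \emph{Cartan subalgebras of tensor products of free quantum group factors with arbitrary factors}, Anal. PDE 12 (2019), 1295--1324.
\bibitem{Lon} R. Longo, \emph{Solution of the factorial Stone--Weierstrass conjecture}, Invent. Math. 76 (1984), 145--155.
\bibitem{Oz1} N. Ozawa, \emph{Solid von Neumann algebras}, Acta Math. 192 (2004), 111--117.
\bibitem{Oz2} N. Ozawa, \emph{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. 2 (2008), 271--280.
\bibitem{Oz3} N. Ozawa, \emph{Examples of groups which are not weakly amenable}, Kyoto J. Math. 52 (2012), 333--344.
\bibitem{OP} N. Ozawa and S. Popa, \emph{On a class of {\rm II}$_1$ factors with at most one Cartan subalgebra}, Ann. of Math. 172 (2010), 713--749.
\bibitem{Pau} V. Paulsen, \emph{Completely bounded maps and operator algebras}, Cambridge Univ. Press, 2002.
\bibitem{Pis} G. Pisier, \emph{Projections from a von Neumann algebra onto a subalgebra}, Bull. Soc. Math. France 123 (1995), 139--153.
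\bibitem{Pop} S. Popa, \emph{Semiregular maximal abelian $*$-subalgebras and the solution to the factor state Stone--Weierstrass problem}, Invent. Math. 76 (1984), 157--161.
\bibitem{PV1} S. Popa and S. Vaes, \emph{Unique Cartan decomposition for {\rm II}$_1$ factors arising from arbitrary actions of free groups}, Acta Math. 212 (2014), 141--198.
\bibitem{PV2} S. Popa and S. Vaes, \emph{Unique Cartan decomposition for {\rm II}$_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. 694 (2014), 215--239.
\bibitem{Ray} Y. Raynaud, \emph{On ultrapowers of non commutative $L_p$ spaces}, J. Operator Theory 48 (2002), 41--68.
\bibitem{Roh} V. A. Rohlin, \emph{On the fundamental ideas of measure theory}, Amer. Math. Soc. Translation 71 (1952).
\bibitem{Sak} S. Sakai, \emph{On the Stone--Weierstrass theorem of $\mathrm{C}^*$-algebras}, T\^ohoku Math. J. 22 (1970), 191--199.
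\bibitem{Sh1} D. Shlyakhtenko, \emph{Free quasi-free states}, Pacific J. Math. 177 (1997), 329--368.
\bibitem{Sh2} D. Shlyakhtenko, \emph{Prime type {\rm III} factors}, Proc. Natl. Acad. Sci. USA 97 (2000), 12439--12441.
\bibitem{Tak} M. Takesaki, \emph{Theory of operator algebras {\rm I}}, Springer, 1979.
\bibitem{Voi} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory {\rm III}: the absence of Cartan subalgebras}, Geom. Funct. Anal. 6 (1996), 172--199.
\end{thebibliography}

\end{document}
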